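\documentclass[11pt]{article}
\usepackage[margin=2.54cm]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\est}{\mathrm{est}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\lev}{\mathrm{lev}}
\newcommand{\core}{\mathrm{core}}
\newcommand{\load}{\mathrm{load}}

\title{Estimating the distance to monotonicity over hypergrids\\ with polylogarithmically many queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
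\maketitle

\begin{abstract}
Order the hypergrid $[n]^d$ coordinate by coordinate. The distance to monotonicity of $f:[n]^d\to\RR$ is the smallest fraction of its values whose replacement gives a monotone function. Deciding whether this distance is zero or at least a small constant takes $\Theta(d\log n)$ queries. Estimating it accurately with polylogarithmically many queries was known to be possible only for $d=1$, where it amounts to estimating the length of the longest increasing subsequence.

We give such an estimator in every dimension. For fixed $d$, $\eps$ and $\delta$, it finds the distance up to a factor $1\pm\eps$ and an additive error $\delta$ with $(\log n)^{O(d)}$ queries. The exponent does not depend on the accuracy. The same holds for the distance to the Lipschitz property. For $d\ge2$, earlier polylogarithmic algorithms had approximation ratio exponential in $d$ or growing with $n$. We also give polylogarithmic estimators for all posets of bounded dimension and all minor-free DAGs.
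\end{abstract}

\section{Introduction}\label{sec:intro}

Let $V$ be a finite set with a partial order $\preceq$. A function $f:V\to\RR$ is \emph{monotone} if $f(x)\le f(y)$ whenever $x\preceq y$. Its \emph{distance to monotonicity}, $\dist(f)$, is the least fraction of points on which it differs from a monotone function. A \emph{tester} queries $f$ and separates $\dist(f)=0$ from $\dist(f)\ge\delta$. An \emph{estimator} has the harder task of reporting $\dist(f)$ itself, up to a small error. Estimation with arbitrarily small additive error is equivalent to fully tolerant testing~\cite{PRR06}.

On the hypergrid $[n]^d$, testing is understood. Chakrabarty and Seshadhri proved that $\Theta(d\log n)$ queries are sufficient~\cite{CS13a} and necessary~\cite{CS13b} for small constant $\delta$. Saks and Seshadhri~\cite{SS17} showed that estimation on the line takes $(\log n)^{O(1)}$ queries, with an exponent independent of the accuracy. Their algorithm is built on the dynamic program for increasing subsequences, which is specific to one dimension. As far as we know, no polylogarithmic estimator with small error was available even for $d=2$. Our main theorem provides one for every $d$.

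\begin{theorem}\label{thm:main}
Let $n\ge4$, $d\ge1$ and $\eps,\delta\in(0,1/2]$. There is a randomized algorithm that, given query access to $f:[n]^d\to\RR$, makes
\[
(\log n)^{O(d)}\cdot\left(\frac{d\log\log n}{\eps\delta}\right)^{O(d^2/\eps^2)}
\]
queries and, with probability at least $2/3$, outputs a number $\est$ with $|\est-\dist(f)|\le\eps\cdot\dist(f)+\delta$. The same holds for the distance to the Lipschitz property, which requires $|f(x)-f(y)|\le\|x-y\|_1$ for all $x,y$.
\end{theorem}

All hidden constants are absolute, and logarithms are to base $2$. For fixed $d,\eps,\delta$, the second factor is $(\log n)^{o(1)}$. Together with the lower bound of~\cite{CS13b}, this shows that in each fixed dimension and for each small fixed error, estimation and testing have polynomially related query complexities.

A shorter argument covers many other posets, at the price of an exponent that depends on $\eps$. A \emph{cover} of a poset is a family of pairs of sets $(I_h,O_h)$ with two properties: $x\preceq y$ for all $x\in I_h$ and $y\in O_h$, and every pair $x\prec y$ lies in some $I_h\times O_h$. Its \emph{size} is $\sum_h(|I_h|+|O_h|)$.

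\begin{theorem}\label{thm:cover}
If an $N$-element poset has a cover of size at most $sN$, where $s\ge1$, then the guarantee of Theorem~\ref{thm:main} for monotonicity can be achieved on it with $(s/\eps\delta)^{O(1/\eps^2)}(\log N)^{O(1)}$ queries.
\end{theorem}

A $2$-hop transitive-closure spanner, with or without Steiner vertices, gives a cover with one pair for each vertex. Known spanners therefore give $s=O(\log^2N)$ for DAGs that exclude a fixed minor~\cite{BGJRW12}, and $s=O(\log^dN)$ for posets of fixed order dimension $d$~\cite{BBG14}.

\subsection{Previous work}\label{sec:prev}

Distance estimation was introduced by Parnas, Ron and Rubinfeld~\cite{PRR06}. They and Ailon et al.~\cite{ACCL07} obtained ratio $2+o(1)$ on the line, and~\cite{SS17} reduced the ratio to $1+\eps$. Newman and Varma~\cite{NV21} proved that a non-adaptive estimator on the line needs $(\log n)^{\Omega(\log(1/\delta))}$ queries. An exponent independent of the accuracy thus requires adaptivity, and our algorithm is adaptive.

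For real-valued functions on $[n]^d$, the early algorithms lose a factor exponential in $d$. Fattal and Ron~\cite{FR10} obtained ratio $O(d\log r)$ for a range of size $r$, which becomes $O(d^2\log n)$ for an arbitrary range. On the hypercube $\{0,1\}^d$, Black, Kalemaj and Raskhodnikova~\cite{BKR20} achieve ratio $O(\sqrt{d\log d})$ with polynomially many queries. Boolean functions on hypergrids are easier, and have estimators whose cost is independent of $n$~\cite{FR10,CGG17}. By~\cite{CS13b}, this is impossible for real values.

The link between distance and matchings of violated pairs goes back to~\cite{DGL99,FLN02}. Lange, Rubinfeld and Vasilyan~\cite{LRV22,LV23} combined it with local matching algorithms. Their bounds depend on the number of points comparable to a given point, which on a hypergrid can be nearly the whole domain. Recent work on general posets treats non-adaptive testing~\cite{Yos26} and estimation in the streaming model~\cite{ABC26}.

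\subsection{Main ideas}\label{sec:ideas}

The distance equals the normalized size of a maximum matching in a bipartite graph of violations. That graph can have degree close to $n^d$. We replace it by a subgraph of small degree $\Delta$ that has nearly the same matching number and whose adjacency lists are cheap to compute. A known local algorithm~\cite{LRY17} then finishes the job. To obtain the subgraph, it suffices to have a random sparse subgraph that meets every induced subgraph containing a large matching. A potential argument shows that a few independent samples are enough. Similar boosting from induced subgraphs appears in~\cite{McG05,BKS23}.

Sampling one random offset at each dyadic scale, in the spirit of~\cite{EKK00}, gives polylogarithmic $\Delta$. This does not suffice for Theorem~\ref{thm:main}, because estimating a matching in general graphs takes $\Delta^{\Omega(1/\eps)}$ probes~\cite{BRR23}. The main work is to bring $\Delta$ down to a power of $\log\log n$.

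We do so by discarding most violations. A violation $(x,y)$ is \emph{narrow} if, in every much larger box around $x$, few points have values between $f(y)$ and $f(x)$. Each point keeps only a few narrow violations, those at the largest scales. As in Solomon's sparsifier~\cite{Sol18}, an edge survives if both of its ends keep it.

The analysis compares this rule with a matching chosen greedily by decreasing volume. The greedy order makes the matched points monotone at scales above their own. It follows that violations among them are almost always narrow. The difficulty is to show that narrow violations with other points, on which $f$ is arbitrary, do not crowd these out. Here we use a fact about arbitrary functions on a grid: at almost every point, the scales that carry many narrow violations form a chain. Along a chain, the monotonicity of the matched points gives a packing bound.

\section{The reduction to sparse samplers}\label{sec:red}

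Let $N=|V|$. The \emph{violation graph} $G_f$ is bipartite, with a left and a right copy of $V$. It has an edge $(x,y)$, called a \emph{violation}, whenever $x\prec y$ and $f(x)>f(y)$. We write $\nu(G)$ for the size of a maximum matching of $G$. For a set $A$ of left vertices and a set $B$ of right vertices, $G[A,B]$ is the induced subgraph. The following fact is standard.

\begin{proposition}\label{prop:match}
$\dist(f)=\nu(G_f)/N$.
\end{proposition}

\begin{proof}
Being a violation is a strict partial order on $V$. The restriction of $f$ to a set $U$ extends to a monotone function exactly when $U$ is an antichain of this order. By the theorems of Dilworth and K\H{o}nig, the largest antichain has size $N-\nu(G_f)$.
\end{proof}

\begin{definition}\label{def:sampler}
Let $G$ be a bipartite graph with $N$ vertices on each side. A \emph{$(\delta,c,D)$-sampler} for $G$ is a random multigraph $H$, made of edges of $G$ and of maximum degree at most $D$, with the following property. Whenever $\nu(G[A,B])\ge\delta N$, the expected number of edges of $H$ in $A\times B$ is at least $cN$. The sampler has \emph{cost} $Q$ if, once its random choices are fixed, the $H$-neighbors of any vertex can be listed with $Q$ queries to $f$.
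\end{definition}

The sampler is not told $A$ and $B$. The rest of the paper constructs samplers and applies the next theorem.

\begin{theorem}\label{thm:red}
Let $\eps,\delta\in(0,1/2]$ and suppose $G$ has a $(\delta^2,c,D)$-sampler of cost $Q$, with $c\le1\le D$. Then $\nu(G)/N$ can be estimated to within $\eps\,\nu(G)/N+5\delta$, with probability at least $3/4$, using $Q\cdot(D/c\eps\delta)^{O(1/\eps^2)}(\log N)^{O(1)}$ queries.
\end{theorem}

\subsection{Performing the reduction}\label{sec:perform}

\begin{claim}\label{clm:boost}
Let $F$ be the union of $T=\lceil1600D/(c\delta^3)\rceil$ independent copies of a $(\delta^2,c,D)$-sampler for $G$. With probability at least $0.99$, $\nu(F)\ge\nu(G)-4\delta N$.
\end{claim}

\begin{proof}
For any subgraph $F$ of $G$, let
\[
\Phi(F)=\min\Big\{\sum_v(p_v+\delta p_v^2)\ :\ p\ge0,\ \ p_x+p_y\ge1\text{ for all }(x,y)\in F\Big\},
\]
and let $p^F$ be the minimizer. A minimum vertex cover is feasible, so
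\[
\sum_vp^F_v\le\Phi(F)\le(1+\delta)\nu(F)\le2N.
\]
If $F\subseteq F'$, then $p^{F'}$ is feasible for $F$. The optimality of $p^F$ gives
\begin{equation}\label{eqn:convex}
\Phi(F')-\Phi(F)\ge\delta\,\|p^{F'}-p^F\|_2^2 .
\end{equation}

Call $F$ \emph{deficient} if $\nu(F)<\nu(G)-4\delta N$. Fix such an $F$ and put $p=p^F$, so that $\sum_vp_v<\nu(G)-3\delta N$. A maximum matching of $G$ has at most $\sum_vp_v+\delta N$ edges with $p_x+p_y>1-\delta$. Hence more than $2\delta N$ of its edges have $p_x+p_y\le1-\delta$. On these edges, $i=\lfloor2p_x/\delta\rfloor$ takes at most $2/\delta$ values. So for some $i$, the sets
\[
A=\{x:p_x\le(i+1)\delta/2\},\qquad B=\{y:p_y\le1-\delta-i\delta/2\}
\]
satisfy $\nu(G[A,B])\ge\delta^2N$. Every pair in $A\times B$ has $p_x+p_y\le1-\delta/2$.

Add a fresh sample $H$ to $F$. If $H$ has $k$ edges in $A\times B$, they contain a matching of size at least $k/D$. On each edge of this matching, $p_x+p_y$ must rise by at least $\delta/2$, which contributes at least $\delta^2/8$ to the squared norm in \eqref{eqn:convex}. Thus the expected increase of $\Phi$ is at least $c\delta^3N/(8D)$.

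Now add the $T$ samples one at a time. If the final union is deficient, then so were all earlier ones. Since $\Phi$ never decreases and is at most $2N$, the probability $\pi$ of this event satisfies $T\pi\cdot c\delta^3N/(8D)\le2N$. So $\pi\le0.01$.
\end{proof}

We use the following result as a black box. It builds on work of Yoshida, Yamamoto and Ito~\cite{YYI12}.

\begin{theorem}[Levi, Rubinfeld and Yodpinyanee~\cite{LRY17}]\label{thm:lry}
Let $F$ be a graph with $2N$ vertices and maximum degree at most $\Delta$, given by adjacency lists, and let $\eps\in(0,1/2]$. There is an algorithm that fixes a random seed and then answers questions of the form ``is $v$ matched?'', reading $(\Delta/\eps)^{O(1/\eps^2)}(\log N)^{O(1)}$ lists per question. With probability at least $0.9$, all answers agree with a single matching of size at least $(1-\eps)\nu(F)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
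The graph $F$ of Claim~\ref{clm:boost} has degree at most $TD$, and each of its lists costs $TQ$ queries. Run the algorithm of Theorem~\ref{thm:lry} on $F$. Ask it about $O(1/\delta^2)$ random left vertices and output the matched fraction. With probability at least $0.9$, the sampling error is at most $\delta$. Adding up the errors and the failure probabilities proves the theorem.
\end{proof}

\subsection{Posets with small covers}\label{sec:cover}

The next proof turns a matching into a complete bipartite graph of violations by splitting at a median, as in~\cite{Yos26}.

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
By Proposition~\ref{prop:match} and Theorem~\ref{thm:red}, it suffices to give, for every $\delta\in(0,1/2]$, a $(\delta,\delta^2/(16s),D)$-sampler of cost $D+1$, where $D=\lceil4s/\delta\rceil$.

Delete the left vertices that lie in more than $D$ sets $I_h$, and the right vertices that lie in more than $D$ sets $O_h$. At most $\delta N/4$ vertices are deleted. For each $h$, draw a uniformly random matching between $I_h$ and $O_h$ that saturates the smaller set. Let $H$ consist of the drawn pairs that are violations and avoid deleted vertices. The bounds on degree and cost are immediate.

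Suppose $\nu(G_f[A,B])\ge\delta N$. Then $G_f[A,B]$ has a matching of size at least $\delta N/2$ that avoids deleted vertices. Assign each of its edges to an $h$ that covers it, and let $m_h$ be the number assigned to $h$. Let $\theta$ be a median of $f(x)$ over these $m_h$ edges $(x,y)$. At least $m_h/2$ of the left ends have value at least $\theta$, and at least $m_h/2$ of the right ends have value below $\theta$. This gives at least $m_h^2/4$ violations in $I_h\times O_h$, each drawn with probability at least $1/(|I_h|+|O_h|)$. By Cauchy--Schwarz, the expected number of edges of $H$ in $A\times B$ is at least $(\sum_hm_h)^2/(4sN)\ge\delta^2N/(16s)$.
\end{proof}

\section{A sampler for hypergrids}\label{sec:grid}

From now on, $V=\{0,\dots,n-1\}^d$ and $N=n^d$. We break ties between equal values of $f$ by the lexicographic order of the points. This does not change $G_f$. Since the sampler only compares values, we may assume that $f$ is injective.

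The \emph{volume} of a pair $x\preceq y$ is $\vol(x,y)=\prod_i(y_i-x_i+1)$, the number of points in the box between them. The \emph{window} of a violation $(x,y)$ is the interval $[f(y),f(x)]$.

Let $\Lambda=(4d)^d$. A \emph{scale} is an element of $J=\{0,\dots,\lceil\log(\Lambda n)\rceil\}^d$, and $L=|J|$ is the number of scales. For $j,k\in J$, we put $|j|=\sum_ij_i$, and we write $j<k$ if $j\le k$ coordinatewise and $j\neq k$. Define
\[
O_j=\prod_i\{0,\dots,2^{j_i}-1\},\qquad \cN_j(x)=\{u\in V:|u_i-x_i|\le3\cdot2^{j_i}\text{ for all }i\}.
\]
A \emph{$j$-edge} is a violation $(x,y)$ with $y-x\in O_j$. We regard $j$ as a label on the edge, so one violation can be a $j$-edge for several $j$.

\subsection{The construction}\label{sec:construct}

Fix $\delta\in(0,1/2]$ and set
\[
\eta=\frac{\delta}{256\,(81\Lambda)^dL^5},\qquad g=\left\lceil\frac{8^{d+1}L^3}{\eta\delta}\right\rceil .
\]
Let $S$ be the least integer with $2^S>g^d$. Note that $S\ge d$ and $g\ge dL$. For $r\in\{0,\dots,S-1\}^d$, let $J_r$ be the set of scales that are congruent to $r$ modulo $S$ in every coordinate. If $j,k\in J_r$ and $|j|<|k|$, then $|j|\le|k|-S$.

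\begin{definition}\label{def:narrow}
Let $j\in J_r$. A $j$-edge $(x,y)$ is \emph{$\xi$-narrow} if, for every $k\in J_r$ with $j<k$, at most $\xi2^{|k|}$ points of $\cN_k(x)$ have values in its window. We call $2\eta$-narrow edges \emph{admissible}.
\end{definition}

\noindent\textbf{The test.} For each $k\in J$, draw $O(7^d\eta^{-1}\log(NL))$ uniform integer offsets from $\prod_i[-3\cdot2^{k_i},3\cdot2^{k_i}]$, a box with at most $7^d2^{|k|}$ integer points. Given a $j$-edge $(x,y)$, add these offsets to $x$ to estimate each count in Definition~\ref{def:narrow}. Accept the edge if, for every relevant $k$, the estimate is at most $1.5\,\eta2^{|k|}$.

Apply a Chernoff bound and a union bound over all triples $(x,y,k)$. With probability at least $1-1/(100N)$, the test accepts every $\eta$-narrow edge and accepts only admissible edges. We draw these offsets once, use them in all copies of the sampler, and assume below that this event holds.

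\medskip
\noindent\textbf{The sampler.} Let $D=\lceil400S^d/\delta\rceil$.
\begin{enumerate}
\item Choose $r$ uniformly. For each $j\in J_r$, choose $s_j\in O_j$ uniformly and independently.
\item The \emph{candidates} are the $j$-edges $(x,x+s_j)$, for $j\in J_r$, that the test accepts.
\item Each left vertex and each right vertex sorts its candidates by decreasing $|j|$, with ties broken in a fixed way, and marks the first $D$.
\item $H$ consists of the candidates marked at both ends.
\end{enumerate}

A vertex finds its marked edges by running the test at most $L$ times. It must then do the same for at most $D$ neighbors. The cost is therefore
\begin{equation}\label{eqn:cost}
Q=O\big(DL^2\,7^d\eta^{-1}\log(NL)\big).
\end{equation}

\begin{lemma}\label{lem:main}
$H$ is a $(\delta,c,D)$-sampler for $G_f$, where $c=\delta^2/(512\,(2\Lambda)^dS^{3d})$.
\end{lemma}

\subsection{The analysis}\label{sec:analysis}

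Fix $A$ and $B$ with $\nu(G_f[A,B])\ge\delta N$. Scan the edges of $G_f[A,B]$ in order of non-increasing volume, and take an edge whenever both of its ends are free. The result is a maximal matching $M_0$, so $|M_0|\ge\delta N/2$. We write $p=(x_p,y_p)$ for its edges. For $p,q\in M_0$,
\begin{equation}\label{eqn:greedy}
\text{if $(x_p,y_q)$ is a violation, then }\vol(x_p,y_q)\le\max\{\vol(p),\vol(q)\}.
\end{equation}
Otherwise $(x_p,y_q)$ would have been scanned while both of its ends were free.

Let $\ell_i(p)=(y_p)_i-(x_p)_i+1$. Give $p$ the scale $j(p)$ with $j_i(p)=\lceil\log(\Lambda\ell_i(p))\rceil$, and the \emph{level} $\lev(p)=|j(p)|$. Then
\begin{equation}\label{eqn:level}
\Lambda^d\,\vol(p)\le2^{\lev(p)}<(2\Lambda)^d\,\vol(p).
\end{equation}
Fix the residue $r$ for which $M=\{p\in M_0:j(p)\in J_r\}$ is largest. Thus
\begin{equation}\label{eqn:size}
|M|\ge\frac{\delta N}{2L}\qquad\text{and}\qquad|M|\ge\frac{\delta N}{2S^d}.
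\end{equation}
All scales in the rest of this subsection belong to $J_r$. By \eqref{eqn:greedy} and \eqref{eqn:level}, for $p,q\in M$,
\begin{equation}\label{eqn:mono}
\text{if }\lev(p),\lev(q)\le t,\ \ x_p\preceq y_q\ \text{ and }\ \vol(x_p,y_q)>2^t,\ \text{ then }f(x_p)<f(y_q).
\end{equation}

A $j$-edge is \emph{live} if it has the form $(x_p,y_q)$ for some $p,q\in M$ of level at most $|j|$. Call $p\in M$ \emph{spoiled} if, for some $j$, the point $x_p$ is the left end of a live $j$-edge that is not $\eta$-narrow.

\begin{claim}\label{clm:narrow}
At most $\delta N/(8L)$ edges of $M$ are spoiled.
\end{claim}

\begin{proof}
Fix scales $j<k$. For $\theta\in\RR$, let $X_\theta$ be the set of left ends of live $j$-edges whose window contains $\theta$. Define the vector $v$ by $v_i=\lfloor2^{k_i}/g\rfloor$. Then
\[
\prod_i(v_i+1)>2^{|k|}/g^d>2^{|j|}.
\]

We first show that the translates $X_\theta+tv$, for $t=0,\dots,g-1$, are pairwise disjoint. If not, then $X_\theta$ contains points $x$ and $x'=x+tv$ with $t\ge1$. Let $(x',y')$ be a live $j$-edge whose window contains $\theta$. Then $x\preceq y'$, $\vol(x,y')>2^{|j|}$ and $f(x)\ge\theta\ge f(y')$. This contradicts \eqref{eqn:mono}.

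For any $u\in V$, the $g$ translates of $X_\theta\cap\cN_k(u)$ fit in a box with at most $8^d2^{|k|}$ points. Hence $|X_\theta\cap\cN_k(u)|\le8^d2^{|k|}/g$.

Suppose $x$ is the left end of a live $j$-edge that fails the $\eta$-narrowness condition at $k$. Then there are more than $\eta2^{|k|}$ points $u$ with $x\in X_{f(u)}\cap\cN_k(u)$. Counting the pairs $(x,u)$ shows that there are at most $8^dN/(g\eta)$ such $x$. Summing over at most $L^2$ choices of $(j,k)$ proves the claim.
\end{proof}

For a left or right vertex $v$, let $w_j(v)$ be the number of admissible $j$-edges at $v$, divided by $2^{|j|}$. This is at most $1$, and it bounds the probability that $v$ has a candidate of scale $j$. Say that $j$ is \emph{significant} for $v$ if $w_j(v)\ge1/L$. The other scales have total weight at most $1$. Call $v$ \emph{branching} if it has two incomparable significant scales.

The windows of all edges at a left vertex $v$ have upper endpoint $f(v)$, so they are nested. The same is true at a right vertex, where $f(v)$ is the lower endpoint. The next claim does not involve $M$.

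\begin{claim}\label{clm:chain}
At most $\delta N/(8L)$ vertices, counting both sides, are branching.
\end{claim}

\begin{proof}
Fix a side and incomparable scales $j,j'$. Let $k$ be their coordinatewise maximum. Then $k\in J_r$, $j<k$ and $j'<k$. For any scale $l$, partition $\ZZ^d$ into the dyadic \emph{$l$-tiles}, with side lengths $2^{l_i}$. The \emph{triple} of a tile is its union with its $3^d-1$ neighbors. Fix a $k$-tile $R$, and let $R^+$ be the set of points of $V$ in its triple. We bound the number of $v\in R$ for which both $j$ and $j'$ are significant.

For such a $v$, let $W$ be the largest window among the admissible $j$-edges and $j'$-edges at $v$. If $x$ is the left end of the edge with this window, then $R^+\subseteq\cN_k(x)$. So at most $b=\lfloor2\eta2^{|k|}\rfloor$ points of $R^+$ have values in $W$. The point $v$ is one of them. We may therefore assume $b\ge1$, which gives $b\ge\eta2^{|k|}$.

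List $R^+$ by increasing value and cut the list into blocks of $b$ points, the last possibly shorter. A \emph{run} is a block together with the next block, if there is one. There are at most $2\cdot3^d/\eta$ runs, each of size at most $4\eta|R|$. The points of $R^+$ with values in $W$ all lie in one run $T$.

For $l\in\{j,j'\}$, let $E_l(T)$ be the set of points of $R$ whose tripled $l$-tile contains at least $2^{|l|}/L$ points of $T$. The other ends of the admissible $l$-edges at $v$ lie in the tripled $l$-tile of $v$ and have values in $W$. Hence $v\in E_j(T)\cap E_{j'}(T)$.

Each point of $T$ lies in $3^d$ tripled $l$-tiles, so
\[
|E_l(T)|\le3^dL\,|T|\le4\cdot3^d\eta L\,|R|.
\]
Within $R$, membership in $E_j(T)$ depends only on the coordinates with $j_i<k_i$. Membership in $E_{j'}(T)$ depends only on those with $j'_i<k_i$. These two sets of coordinates are disjoint, so the two events are independent for a uniform point of $R$. Summing over runs, the number of vertices in question is at most
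\[
\frac{2\cdot3^d}{\eta}\,(4\cdot3^d\eta L)^2\,|R|=32\cdot27^d\,\eta L^2\,|R|.
\]
Since $2^{k_i}\le2\Lambda n$, the $k$-tiles that meet $V$ have total size at most $(3\Lambda)^dN$. There are two sides and at most $L^2/2$ unordered pairs $\{j,j'\}$. The total is at most $32\,(81\Lambda)^d\eta L^4N=\delta N/(8L)$.
\end{proof}

We can now bound the weight of the edges that compete with live edges for marks.

\begin{claim}\label{clm:load}
$\displaystyle\sum_{p\in M}\ \sum_{j:\,|j|>\lev(p)}\big(w_j(x_p)+w_j(y_p)\big)\le12N$.
\end{claim}

\begin{proof}
We show that the terms $w_j(x_p)$ sum to at most $6N$, by counting each edge at its right end $z$. For $\omega\in[0,1)^d$, let $z(j,\omega)$ be the point with coordinates $z_i-\lfloor\omega_i2^{j_i}\rfloor$. Let $\Omega_j(z)$ be the set of $\omega$ such that
\begin{itemize}
\item $z(j,\omega)=x_p$ for some $p\in M$ with $\lev(p)<|j|$, and
\item $(x_p,z)$ is an admissible $j$-edge.
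\end{itemize}
Writing $\mu$ for Lebesgue measure, our sum equals $\sum_z\sum_j\mu(\Omega_j(z))$, and $\mu(\Omega_j(z))\le w_j(z)$. A branching $z$ contributes at most $L$, so by Claim~\ref{clm:chain} all of them together contribute at most $N$. It remains to show that every other $z$ contributes at most $5$.

The scales that are not significant for $z$ contribute at most $1$. The significant ones form a chain $j^1>j^2>\dots>j^h$, with $h\le L$. For $a<h$, let $W_a$ be the largest window among the admissible edges at $z$ of scales $j^{a+1},\dots,j^h$. Let $\Omega'_a$ consist of the $\omega\in\Omega_{j^a}(z)$ for which $f(z(j^a,\omega))\notin W_a$. Put $\Omega'_h=\Omega_{j^h}(z)$.

The edge with window $W_a$ is $2\eta$-narrow. If $x$ is its left end, then $\cN_{j^a}(x)$ contains every point of $V$ of the form $z(j^a,\omega)$. So passing to $\Omega'_a$ removes measure at most $2\eta$. Over all $a$, the loss is at most $2\eta L\le1$.

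Let $\mathbf 1$ be the all-ones vector. We show that the sets $\Omega'_a+(a/g)\mathbf 1$ are pairwise disjoint. If not, there are $a<b$, $\omega\in\Omega'_a$ and $\omega'\in\Omega'_b$ with $\omega\ge\omega'+(1/g)\mathbf 1$. Put $k=j^a$, and write $x_p=z(k,\omega)$ and $x_q=z(j^b,\omega')$. Since $j^b\le k$, every coordinate satisfies
\[
(x_q)_i-(x_p)_i\ \ge\ \lfloor\omega_i2^{k_i}\rfloor-\lfloor\omega'_i2^{k_i}\rfloor\ \ge\ \lfloor2^{k_i}/g\rfloor .
\]
Thus $x_p\preceq x_q\preceq y_q$ and $\vol(x_p,y_q)>2^{|k|}/g^d>2^{|k|-S}$. Both $p$ and $q$ have level less than $|k|$, and hence at most $|k|-S$. So \eqref{eqn:mono} gives $f(x_p)<f(y_q)$.

On the other hand, $f(x_p)$ exceeds $f(z)$ and lies outside $W_a$, while $W_a$ contains $[f(z),f(x_q)]$. Hence $f(x_p)>f(x_q)>f(y_q)$, a contradiction.

The disjoint sets lie in $[0,1+L/g]^d$, which has measure at most $(1+1/d)^d<3$. So $z$ contributes at most $1+1+3=5$.

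The terms $w_j(y_p)$ are handled symmetrically. Count at the left end $z$, and use the points with coordinates $z_i+\lfloor\omega_i2^{j_i}\rfloor$. A failure of disjointness now gives $x_q\preceq y_q\preceq y_p$, with the same bounds on volume and levels, and $f(y_p)<f(y_q)<f(x_q)$. This again contradicts \eqref{eqn:mono}.
\end{proof}

For an end $v$ of $p\in M$, define
\[
\load(v)=\sum_{j:\,|j|\ge\lev(p)}w_j(v).
\]
Remove from $M$ the spoiled edges, the edges with a branching end, and the edges whose inner sum in Claim~\ref{clm:load} exceeds $48N/|M|$. By the three claims and \eqref{eqn:size}, each of these groups has at most $|M|/4$ edges. The remaining set $M'$ satisfies
\[
|M'|\ge\rho N,\qquad\text{where }\rho=\frac{\delta}{8S^d}.
\]
Distinct scales with $|j|=\lev(p)$ are incomparable. At a vertex that is not branching, at most one of them is significant, so their total weight is at most $2$. Therefore every end $v$ of an edge of $M'$ has
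\begin{equation}\label{eqn:load}
\load(v)\le2+48N/|M|\le100S^d/\delta .
\end{equation}

The last claim shows that there are many live edges between the ends of $M'$.

\begin{claim}\label{clm:many}
There is a set $\mathcal E$ of distinct violations $e$, each with a scale $j_e$, such that:
\begin{enumerate}
\item each $e$ is a live $j_e$-edge of the form $(x_p,y_q)$ with $p,q\in M'$;
\item $\sum_{e\in\mathcal E}2^{-|j_e|}\ge(2\Lambda)^{-d}\rho^2N/4$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $\core(p)$ be the set of points $u$ with $x_p\preceq u\preceq y_p$ such that, for every $i$, both $u_i-(x_p)_i+1$ and $(y_p)_i-u_i+1$ are at least $\ell_i(p)/(4d)$. Each of these $2d$ conditions excludes at most a $1/(4d)$ fraction of the box. So $|\core(p)|\ge\vol(p)/2$.

Let $\cP$ be the set of pairs $(p,q)$ of edges of $M'$ such that their cores meet and $q$ does not precede $p$ in the greedy scan. We allow $q=p$. Define
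\[
\phi(u)=\sum_{p\in M':\,u\in\core(p)}\frac1{|\core(p)|},
\]
so that $\sum_u\phi(u)=|M'|$. By Cauchy--Schwarz,
\begin{equation}\label{eqn:cs}
\rho^2N\le\sum_u\phi(u)^2\le2\sum_{(p,q)\in\cP}\frac{|\core(p)\cap\core(q)|}{|\core(p)|\,|\core(q)|}\le4\sum_{(p,q)\in\cP}\frac1{\vol(p)} .
\end{equation}

Take $(p,q)\in\cP$ and a point $u$ in both cores. Then $x_p\preceq u\preceq y_q$ and $x_q\preceq u\preceq y_p$. At least one of $(x_p,y_q)$ and $(x_q,y_p)$ is a violation, since otherwise
\[
f(x_p)\le f(y_q)<f(x_q)\le f(y_p)<f(x_p).
\]
Choose one such violation $e$, and put $j_e=j(p)$.

As $u\in\core(p)$, the $i$th side of the box of $e$ has length at least $\ell_i(p)/(4d)$. By \eqref{eqn:greedy}, $\vol(e)\le\vol(p)$. Hence the $i$th side has length at most $(4d)^{d-1}\ell_i(p)\le2^{j_i(p)}$, and $e$ is a $j_e$-edge.

Since $\vol(q)\le\vol(p)$, \eqref{eqn:level} gives $\lev(q)<\lev(p)+d$. The two levels are congruent modulo $S\ge d$, so $\lev(q)\le\lev(p)$. Thus $e$ is live.

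The ends of $e$ determine $\{p,q\}$, so different elements of $\cP$ give different violations. Finally, $2^{-|j_e|}\ge(2\Lambda)^{-d}/\vol(p)$ by \eqref{eqn:level}, and \eqref{eqn:cs} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
The degree bound holds by construction. With probability $S^{-d}$, the sampler chooses the residue $r$ fixed above. Condition on this, and take $e=(x,y)\in\mathcal E$ with $j=j_e$.

The edge $e$ lies in $A\times B$. It is $\eta$-narrow, because it is live and no edge of $M'$ is spoiled. So it becomes a candidate of scale $j$ when $s_j=y-x$, which has probability $2^{-|j|}$.

Condition also on $s_j=y-x$. The other offsets remain independent and uniform. A candidate that precedes $e$ at $x$ or at $y$ is admissible and has a scale $k\ne j$ with $|k|\ge|j|$. As $e$ is live, $|j|$ is at least the level of the edges of $M'$ that contain $x$ and $y$. By \eqref{eqn:load}, the expected number of such candidates is at most
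\[
\load(x)+\load(y)\le200S^d/\delta\le D/2.
\]
With probability at least $1/2$, there are fewer than $D$ of them, and then both ends mark $e$.

Summing over $\mathcal E$, the expected number of edges of $H$ in $A\times B$ is at least
\[
S^{-d}\cdot\frac12\cdot(2\Lambda)^{-d}\frac{\rho^2N}{4}=cN. \qedhere
\]
\end{proof}

\subsection{The final bound}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Use the sampler with parameter $\delta_0=2^{-d}(\delta/5)^2$ in place of $\delta$. The factor $2^{-d}$ is needed only for the Lipschitz property. We have $L\le(\log n)^d(2d)^{O(d)}$, and so $S\le K^{O(1)}$, where $K=(d\log\log n)/\delta$. By Lemma~\ref{lem:main} and \eqref{eqn:cost},
\[
D\le K^{O(d^2)},\qquad1/c\le K^{O(d^2)},\qquad Q\le(\log n)^{O(d)}K^{O(d^2)}.
\]
Apply Theorem~\ref{thm:red} with $\delta/5$, together with Proposition~\ref{prop:match}. This gives the stated error and number of queries. Including the failure of the test, the total failure probability is below $1/3$.

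For the Lipschitz property, let $G$ be the bipartite graph with an edge $(x,y)$ whenever $f(x)-f(y)>\|x-y\|_1$. By the triangle inequality, this relation is a strict partial order. If $U$ is a nonempty antichain of it, then $x\mapsto\min_{u\in U}(f(u)+\|x-u\|_1)$ is Lipschitz and agrees with $f$ on $U$. As in Proposition~\ref{prop:match}, the distance to the Lipschitz property is $\nu(G)/N$.

For $\sigma\in\{-1,1\}^d$, reverse the axes with $\sigma_i=-1$. In the resulting order, let $G_\sigma$ be the violation graph of $x\mapsto f(x)+\langle\sigma,x\rangle$. If $x\preceq y$ in this order, then $\langle\sigma,y-x\rangle=\|y-x\|_1$. Hence $G=\bigcup_\sigma G_\sigma$.

If $\nu(G[A,B])\ge(\delta/5)^2N$, then $\nu(G_\sigma[A,B])\ge\delta_0N$ for some $\sigma$. So choosing $\sigma$ uniformly and running the sampler for $G_\sigma$ gives a $((\delta/5)^2,2^{-d}c,D)$-sampler for $G$. The $2^d\le N$ tests are all correct with probability at least $0.99$, and Theorem~\ref{thm:red} applies as before.
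\end{proof}

\section{Conclusion}

In every fixed dimension, the distances of a real-valued function to monotonicity and to the Lipschitz property can be estimated to any fixed accuracy with $(\log n)^{O(d)}$ queries. The proof rests on a locally computable subgraph of the violation graph that preserves the matching number up to a small additive error and has degree polynomial in $\log\log n$.

The bound is not known to be optimal, and a gap remains between it and the $\Omega(d\log n)$ lower bound of~\cite{CS13b}. Our sampler inspects all scales, although Claim~\ref{clm:chain} shows that at most points only a chain of $O(d\log(\Lambda n))$ scales in each residue class is significant. Can this chain be found directly, giving $(\log n)^{1+o(1)}$ queries for each fixed $d$? Our methods also do not settle estimation on an arbitrary $N$-element poset, where small covers need not exist. Is $N^{o(1)}$ possible there?

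\end{document}
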